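# Volume-order fluctuations in the number of nodal domains of random eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of nodal domains of a random spherical harmonic of degree $n$ on $S^d$ has variance at least $cn^d$, for every $d\ge2$. For $d=2$ this is the order predicted by Bogomolny and Schmit. The previous lower bound, due to Nazarov and Sodin, was a small unspecified power of $n$. The method also applies to Berry's random waves and to random eigenfunctions of the harmonic oscillator.

## 1. Introduction

Let $f_n$ be the Gaussian spherical harmonic of degree $n$ on $S^d$, and let $N(f_n)$ be its number of nodal domains. For $d=2$, the percolation model of Bogomolny and Schmit [BS] predicts that the mean and the variance of $N(f_n)$ both have order $n^2$. Nazarov and Sodin [NS1] proved this for the mean. For the variance, the best bounds I know are theirs [NS1, NS2]:
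$$n^{\sigma_0}\lesssim \operatorname{Var}N(f_n)\lesssim n^{4-2/15},$$
where $\sigma_0>0$ is small and unspecified.

For Berry's monochromatic wave in a ball of radius $R$ in $\mathbb R^d$, Beliaev, McAuley and Muirhead [BMM2] proved the upper bound $R^{(3d+1)/2}$. They also proved lower bounds of the expected order for certain nonzero levels of the planar wave [BMM1], and for certain fields with short-range correlations [BMM1, BMM3]. These lower bounds do not cover nodal sets of eigenfunctions.

Hanin, Zelditch and Zhou [HZZ] computed the mean nodal volume of random eigenfunctions of the harmonic oscillator, and asked for an extension of the Nazarov–Sodin theory to them.

**Theorem 1.** For every $d\ge2$ there is $c>0$ such that $\operatorname{Var}N(f_n)\ge cn^d$ for all large $n$. On $S^2$,
$$cn^2\le \operatorname{Var}N(f_n)\le Cn^3.$$

**Theorem 2.** Let $d\ge 2$.

1. The number of nodal domains of Berry's wave with closure in $B(0,R)$ has variance at least $cR^d$ for large $R$.
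2. Let $\Phi_h$ be the Gaussian eigenfunction of $\frac12(-h^2\Delta+|x|^2)$ with eigenvalue $E$, as in [HZZ]. Let $0<|x_0|^2<2E$ and let $r>0$ be small. As $h\to0$, the number of nodal domains of $\Phi_h$ with closure in $B(x_0,r)$ has variance at least $ch^{-d}$ if $d\ge3$, and at least $h^{-2+o(1)}$ if $d=2$.

The planar case uses a geometric estimate that gains a power over the bound given by nodal length.

**Theorem 3.** There is $\sigma>0$ with the following property. For Berry's planar wave, and for $f_n$ on the two-sphere of radius $n+\frac12$, the number of nodal domains of diameter at least $t\ge1$ that meet a given ball of radius $t$ has $L^2$ norm at most $Ct^{1-\sigma}$.

Theorem 1 proves the lower half of the Bogomolny–Schmit variance prediction. A matching upper bound is not proved here.

**Method.** As in [NS2], we write the field as $f+\alpha g$, with $g$ an independent copy of $f$, and condition on $f$. At some saddles of $f$, the value of $g$ decides whether two small domains merge. We correlate the nodal count with a sum $T$ of Hermite polynomials of $g$ at these saddles.

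The difficulty is that all the other domains might cancel this correlation. However, a domain passing through $k$ unstable places can be found by making about $k$ adaptive linear measurements of $g$. We show that so few measurements reveal little about $T$, despite the long-range correlations.

The inequality behind this is a Gaussian, higher-order relative of the revealment inequality of Schramm and Steif [SS]. Summing cluster by cluster is in the spirit of Aizenman, Kesten and Newman [AKN]. Gaining a constant factor at each scale, as in Theorem 3, is in the spirit of Aizenman and Burchard [AB].

## 2. A general statement

Let $R$ be large. Let $f=f_R$ be a smooth centred Gaussian field of unit variance, with covariance $K$, in one of two settings.

* **(a)** $f$ is defined on the round $d$-sphere $G$ of radius $R$, and is even or odd. Put $\delta(x,y)=\min_\pm\operatorname{dist}(x,\pm y)$.
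* **(b)** $f$ is defined on $B(0,2R)\subset\mathbb R^d$. Put $G=B(0,R)$ and $\delta(x,y)=|x-y|$.

Let $N(f)$ count the nodal domains with closure in $G$. Let $j(|y|)$ be the average of $e^{iy\cdot\vartheta}$ over $\vartheta\in S^{d-1}$. This is the covariance of Berry's wave. We assume the following, uniformly in $R$.

* **(A1)** The derivatives of $K$ of each order are bounded.
* **(A2)** $|K(x,y)|\le C(1+\delta(x,y))^{-(d-1)/2}$.
* **(A3)** For some continuous $\kappa=\kappa_R$ with values in $[1/C,C]$, we have $K(\exp_xu,\exp_xv)-j(\kappa(x)|u-v|)\to0$ as $R\to\infty$, uniformly in $x$ and locally uniformly in $u,v$.

Write $f(x)=\langle\xi,K_x\rangle$, where $\xi$ is a standard Gaussian in a Hilbert space $\mathcal H$ and the $K_x$ are unit vectors. For an orthogonal projection $P$, put $Pf(x)=\langle P\xi,K_x\rangle$.

A quantity is *negligible in $t$* if it is $O(t^{-A})$ for every $A$, uniformly in $R$ and in the location. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. For $d=2$ we consider one more condition.

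* **(A4)** The conclusion of Theorem 3 holds with some $\sigma\in(0,1)$. Moreover, for each ball $B$ of radius $t$ there is a projection $P$ of rank $O(t)$ such that $\|f-Pf\|_{C^1(B)}\le e^{-ct}$ w.o.p.

**Theorem 4.** Assume (A1)–(A3). If $d\ge3$, or if $d=2$ and (A4) holds, then $\operatorname{Var}N(f)\ge cR^d$ for large $R$. In all cases, $\operatorname{Var}N(f)\ge R^{d-o(1)}$.

Sections 3–7 prove Theorem 4. Sections 8 and 9 verify its hypotheses and prove the upper bound.

## 3. Adaptive linear queries

Let $\xi$ be a standard Gaussian vector in a finite-dimensional Euclidean space. An *algorithm of cost $k$* successively reveals $\langle\xi,u_1\rangle,\dots,\langle\xi,u_k\rangle$, choosing each $u_i$ as a function of the earlier answers. Our queries will always come from finite lists, so finite dimension is no restriction.

By Gram–Schmidt, we may take the $u_i$ orthogonal and of norm $0$ or $1$. Let $\mathcal F_i$ be generated by the first $i$ answers, and let $P_i$ be the projection onto the span of $u_1,\dots,u_i$. By induction, given $\mathcal F_i$, the vector $(I-P_i)\xi$ is standard Gaussian in $\ker P_i$.

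**Lemma 5.** Let $T$ be a polynomial in $\xi$ with no Hermite components of degree less than $s$, where $s\geq1$. Then
$$\mathbb E\,\mathbb E[T|\mathcal F_k]^2\le \mathbb E\sum_{i=1}^k\big\|\mathbb E[\nabla^sT|\mathcal F_k](u_i,\cdot,\dots,\cdot)\big\|_{HS}^2 .$$

*Proof.* Given $\mathcal F_i$, expand $T$ in Hermite polynomials of $(I-P_i)\xi$. Let $B_i$ be the squared norm of the part of degree less than $s$. Then $B_0=0$ and $B_k\ge\mathbb E[T|\mathcal F_k]^2$.

Condition on $\mathcal F_{i-1}$ and suppose $u_i\ne0$. Put $Z=\langle\xi,u_i\rangle$, and let $y$ be orthonormal coordinates on $\ker P_i$. In orthonormal Hermite polynomials, write $T=\sum c_{a,\mu}h_a(Z)h_\mu(y)$. Then
$$\mathbb E[B_i|\mathcal F_{i-1}]-B_{i-1}=\sum_{|\mu|<s}\ \sum_{a\ge s-|\mu|}c_{a,\mu}^2 .$$
For $|\mu|<s$ and $b=s-|\mu|$,
$$\mathbb E[\partial_Z^b\partial_y^\mu T|\mathcal F_i]=\sqrt{\mu!}\sum_{a\ge b}c_{a,\mu}\sqrt{\tfrac{a!}{(a-b)!}}\;h_{a-b}(Z).$$
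This has second moment at least $\sum_{a\ge b}c_{a,\mu}^2$. As $\mu$ varies, these are distinct entries of the tensor $\mathbb E[\nabla^sT(u_i,\cdot)|\mathcal F_i]$. Hence
$$\mathbb EB_i-\mathbb EB_{i-1}\le\mathbb E\|\mathbb E[\nabla^sT(u_i,\cdot)|\mathcal F_i]\|_{HS}^2.$$
By Jensen's inequality we may replace $\mathcal F_i$ by $\mathcal F_k$ on the right. Now sum over $i$. ∎

Let $g(x)=\langle\xi,K_x\rangle$ satisfy (A2). We allow $\xi$ to contain extra coordinates independent of $g$. Let $X$ be a finite set that is $\rho$-separated for $\delta$, with $\rho\ge1$. With $H_q$ the monic Hermite polynomials, put
$$T=\sum_{x\in X}H_{11}(g(x)),\qquad \beta=\frac d{2(d-1)}\le1. \tag{1}$$

**Proposition 6.** If $Y$ is the output of an algorithm of cost $k$, and $v_x=|P_kK_x|^2$, then
$$|\mathbb E\,YT|\lesssim\|Y\|_2\Big(\mathbb E\sum_{x\in X}v_x^5\Big)^{1/2}\lesssim\|Y\|_2\big(k^{1/2}+\rho^{-d/2}k^\beta\big). \tag{2}$$

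*Proof.* Apply Lemma 5 with $s=7$. We have
$$\mathbb E[\nabla^7T|\mathcal F_k]=C\sum_xA_xK_x^{\otimes7},\qquad A_x=m_x^4-6v_xm_x^2+3v_x^2,$$
where $m_x=\sum_i\langle K_x,u_i\rangle\langle\xi,u_i\rangle$. The Gram matrix $(K(x,y)^6)$ of the tensors $K_x^{\otimes 6}$ has bounded row sums by (A2). Therefore
$$\mathbb E\,\mathbb E[T|\mathcal F_k]^2\lesssim\sum_x\mathbb EA_x^2v_x\lesssim\sum_x\mathbb E(m_x^{10}+v_x^5).$$
Realize the answers as increments of a Brownian motion. Then $m_x$ is a stochastic integral with quadratic variation $v_x$. The Burkholder–Davis–Gundy inequality gives $\mathbb Em_x^{10}\lesssim\mathbb Ev_x^5$, and the first bound follows.

For the second, let $X_\lambda=\{x:v_x\ge\lambda\}$ have $m$ points. By Cauchy–Schwarz for the Hilbert–Schmidt product,
$$(\lambda m)^2\le\Big(\operatorname{tr}P_k\sum_{x\in X_\lambda}K_x\otimes K_x\Big)^2\le k\sum_{x,y\in X_\lambda}K(x,y)^2\lesssim km\big(1+\rho^{1-d}m^{1/d}\big).$$
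The last step uses that the $i$-th nearest neighbour of a point is at distance $\gtrsim\rho i^{1/d}$. It follows that $m\lesssim k\lambda^{-2}+\rho^{-d}k^{2\beta}\lambda^{-4\beta}$. Multiply by $\lambda^5$ and sum over dyadic $\lambda\le1$. ∎

From now on, $g$ is an independent copy of $f$, and
$$F=f+\alpha g,\qquad 0<\alpha\le1.$$
Thus $N(F)$ has the law of $N(f)$. **The set $X$ and all algorithms may depend on $f$. Only queries of $g$ and of auxiliary noise are charged.** We apply (2) conditionally on $f$. Note that $\mathbb E[T|f]=0$.

**Lemma 7.** Suppose that for $t=t_0,2t_0,4t_0,\dots$ there is $Y_t$ of cost $t^{O(1)}$ such that $\|Y-Y_t\|_2$ is negligible in $t$. Then $\mathbb E(Y-Y_{t_0})T$ is negligible in $t_0$.

*Proof.* Apply (2) to each $Y_{2t}-Y_t$ and sum. ∎

## 4. Finding nodal domains by queries

Write $|u|_1=(u^2+|\nabla u|^2)^{1/2}$. Say that $v$ is *$\epsilon$-close* to $u$, where $\epsilon<1/2$, if $|u|_1>0$ and $|v-u|_1\le\epsilon|u|_1$ pointwise. In that case put $u_s=u+s(v-u)$, and consider the flow of
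$$V_s=-(v-u)\nabla u_s/|u_s|_1^2,\qquad 0\le s\le1 .$$
Along it, $\frac d{ds}u_s=(v-u)u_s^2/|u_s|_1^2$, so the sign of $u_s$ is preserved. The flow therefore matches the nodal domains of $u$ with those of $v$. Its speed satisfies
$$|V_s|\le2|v-u|/|u|_1<1. \tag{3}$$
In particular, this matching can be used locally.

Fix a maximal $1$-separated set of *sites* $z$. Fix a smooth partition of unity $(\chi_z)$ with bounded derivatives, each $\chi_z$ compactly supported in the open ball $B(z,2)$. In case (b), we do this on a fixed-width neighbourhood of $G$ and tacitly intersect large balls with that neighbourhood. Let $\nu_z(u)$ be the number of components of $B(z,4)\cap\{u\ne0\}$ that meet $B(z,2)$.

By (A1), all $C^p$ norms of $f$ on unit balls have uniformly Gaussian tails. By (A1) and (A3), the vector $(f(x),\nabla f(x))$ is uniformly nondegenerate. Consequently
$$\mathbb P\big(\inf_{B(z,2)}|f|_1\le s\big)\lesssim s\log^C(1/s),\qquad 0<s<1/2. \tag{4}$$
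Indeed, if this event occurs and the local $C^2$ norm is at most $A\ge1$, then $|f|_1\lesssim As$ on a ball of radius $s$. The expected volume of such points is $O((As)^{d+1})$. Take $A=2\log(1/s)$.

**Lemma 8.** There are a function $\omega=\omega(t)\to\infty$, with $\omega=O(\log t)$, and linear maps
$$\pi_{z,t}u=\sum_{i\le t^{o(1)}}\lambda_{z,i}(u)p_{z,i}$$
with the following properties. The $p_{z,i}$ are polynomials in normal coordinates at $z$, with degree and $C^2(B(z,5))$ norm at most $t^{o(1)}$. The functionals satisfy $|\lambda_{z,i}(u)|\lesssim\sup_{B(z,C)}|u|$. On any given ball of radius $O(t)$, w.o.p.:

1. $\|u\|_{C^3}\le\log t$ and $\|u-\pi_{z,t}u\|_{C^2(B(z,5))}\le t^{-3\omega}$ for $u=f,g$ and all sites $z$.
2. $|F|_1\ge t^{-\omega}$. In case (b), no nodal domain $D$ of $F$ in the ball has $|\sup_D|x|-R|\le t^{-\omega}$.
3. Every $u$ that is $\frac14$-close to $F$ on $B(z,5)$ has $\nu_z(u)\le t^{o(1)}$.

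*Proof.* Truncate the Chebyshev expansion on $[-5,5]^d$ at degree $t^\varepsilon$. For fixed $\varepsilon$ and $\omega$, part 1 holds w.o.p. by smoothness. By (4), the first assertion of part 2 fails with probability $O(t^{d+1-\omega})$.

If the second assertion fails, then $F$ and its nonradial derivatives vanish at a point within $s=t^{-\omega}$ of $\partial G$. The argument for (4), applied to these $d$ functions in a shell of width $4s$, gives the same probability bound. Now let $\varepsilon\to0$ and $\omega\to\infty$ slowly enough.

For part 3, the flow between $u$ and $\pi_{z,t}F$ shows that $\nu_z(u)$ is at most the number of components of $B(z,3)\cap\{\pi_{z,t}F\ne0\}$. For a polynomial of degree $q$, that number is $O(q^d)$ [W]. ∎

In particular, $\nu_z(F)$ has bounded moments of every order. All our approximations will be bounded by powers of $t$. The exceptional events therefore contribute negligibly in $L^2$.

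Put $F^t=f+\alpha\sum_z\chi_z\pi_{z,t}g$. On a ball of radius $O(t)$, w.o.p., the flow matches the domains of $F$ and $F^t$ with negligible displacement. It also preserves the property $\overline D\subset G$.

**Exploration.** Suppose that
$$u=u_0+\alpha\sum_{z\in S}\chi_zg_z,$$
where $u_0$ and the set of sites $S$ depend only on $f$, and each $g_z$ costs $t^{o(1)}$ queries. For a nodal domain $D$ of $u$, put
$$S(D)=\{z\in S:D\cap B(z,2)\ne\emptyset\}.$$
Given a root $z$, a number $k\ge1$ and an open set $U$, we can find all domains $D$ that meet $B(z,2)$ and satisfy $\overline D\subset U$ and $|S(D)|\le k$. The procedure is as follows.

First reveal the sites of $S$ within distance $6$ of $z$. This determines $\nu_z(u)$. Abort with output $0$ if it exceeds the bound in Lemma 8(3). Otherwise, continue each of these $\nu_z(u)$ components through the part of $U$ outside the supports of the unrevealed $\chi_{z'}$. Whenever the component meets $B(z',2)$ for an unrevealed $z'\in S$, reveal $g_{z'}$. Abandon the component if it meets more than $k$ such balls in total, revealed or not, or if its closure meets $\partial U$.

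Every site revealed during this growth belongs to $S(D)$. If the growth ends without abandonment, the closure of the component avoids all unrevealed supports, so the component is all of $D$. **The total cost is $kt^{o(1)}$.**

## 5. Switches

We need a saddle whose effect on the nodal count is decided locally.

Let $r_1$ be the first zero of $j$, and let $r_2$ be the next critical point. The equation $j''+(d-1)j'/r+j=0$ shows that $j^2+j'^2$ is strictly decreasing. Hence $j<0$ on $(r_1,r_2]$, and $|j(r)|<|j(r_2)|$ for $r>r_2$. With $p=r_1e_1$, put
$$u_*(y)=j(|y-p|)+j(|y+p|),\qquad O=B(p,r_2)\cup B(-p,r_2).$$
Then $u_*<0$ on $\partial O$, and on $\overline O\cap\{y_1=0\}$ except at the origin. The origin is a critical point with value zero. Its Hessian is diagonal, with one positive entry $2j''(r_1)$ and $d-1$ negative entries $2j'(r_1)/r_1$. Fix a closed ball $B_*$ containing $\overline O$ in its interior.

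**Lemma 9.** There are small $r_0,c_0>0$ and a radial function $\varphi\in C_c^\infty(B(0,r_0))$ such that the following holds whenever $\|u-u_*\|_{C^2(B_*)}<2c_0$.

The function $u$ has exactly one critical point in $B(0,r_0)$, with value $v(u)$, and $|u-\varphi|_1\ge c$ on that ball. If $v(u)<0$, the nodal domains of $u-\varphi$ and of $u$ correspond bijectively and agree outside $B(0,r_0)$. If $v(u)>0$, the same holds except that two domains contained in $O$ merge into one.

*Proof.* Choose $r_0$ so that the Hessian of $u_*$ is nearly constant on $B(0,r_0)$. Choose $\varphi\ge0$ with small $C^2$ norm, equal to a constant $c'>0$ near $0$. Then take $c_0$ small.

For $0\le s\le1$, the function $u-s\varphi$ has a single critical point $y^*$ in $B(0,r_0)$, with value $v(u)-sc'$. As $s$ decreases from $1$ to $0$, the nodal set changes by an isotopy in $B(0,r_0)$, apart from one Morse surgery if $v(u)>0$.

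At the surgery, the function is negative on the connected set $\partial O\cup(O\cap\{y_1=y_1^*\})\setminus\{y^*\}$. Near $y^*$ this follows from concavity on the hyperplane, and elsewhere from closeness to $u_*$. This set separates the two positive cones at $y^*$ and connects the negative ones. So two positive domains merge, and no negative domain splits. ∎

**Parameters.** Fix $a\in(0,1/10]$. For large $L\le R$, put
$$\alpha=L^{-a},\qquad \tau=\alpha\log^2L,\qquad \rho=\alpha^{-1/(2d)},\qquad \eta=\rho^{-1/4},\qquad k_0=\eta^{-1/8}.$$
In this section and the next, $o(1)$ and w.o.p. refer to $L\to\infty$, uniformly in $R\ge L$.

**Cells.** Divide $G$ into the open Voronoi cells $\Omega$ of a maximal $L$-separated set, and let $\Gamma_0$ be the union of the walls between them. When $L=R$, we instead use the single cell $G$ and put $\Gamma_0=\emptyset$. Let $\Gamma=\Gamma_0\cup\partial G$. There are $O((R/L)^d)$ cells. For $1\le s\le L$, the $s$-neighbourhood of $\Gamma$ has volume $O(sL^{d-1})$ near each cell.

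Near a point $x$, use the coordinates $y\mapsto\exp_x(y/\kappa(x))$. Let $B_x$ and $\varphi_x$ correspond to $B(0,r_0)$ and $\varphi$. Call $x\in G$ a *switch* if:

1. $\delta(x,\Gamma)>\rho$, and in case (a), $x$ lies in the upper hemisphere at distance more than $\rho$ from the equator;
2. $\nabla f(x)=0$ and $|f(x)|<\alpha/10$;
3. in some orthonormal frame at $x$, $\|f-u_*\|_{C^2(B_*)}<c_0$;
4. $|f|_1>\tau$ on $\overline{B(x,\rho)}\setminus B_x$.

Let $X$ be the set of switches. It is $\rho$-separated for $\delta$. Define $T$ by (1).

**Lemma 10.** We have $\mathbb E|X|\asymp\alpha R^d$ and $\mathbb ET^2\lesssim\alpha R^d$.

*Proof.* Let $p_x$ be the density of $(f(x),\nabla f(x))$. The Kac–Rice formula [AW, Chapter 6] gives
$$\mathbb E|X|=\int\!\!\int_{|v|<\alpha/10}p_x(v,0)\,\mathbb E\big[|\det\nabla^2f(x)|\,\mathbf 1_{\text{3 and 4}}\ \big|\ f(x)=v,\nabla f(x)=0\big]\,dv\,dx,$$
where $x$ ranges over the set in condition 1. This set has volume $\asymp R^d$. The upper bound on $\mathbb E|X|$ follows, and $\mathbb ET^2\lesssim\mathbb E|X|$ by (A2).

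As $L\to\infty$, the conditioned field converges locally to Berry's wave conditioned to have zero $1$-jet at the origin. The function $u_*$ lies in the Cameron–Martin space of this limit, and hence in its support. So condition 3 has conditional probability at least $c$. It also forces $|\det\nabla^2f(x)|\ge c$.

The $1$-jets at $x$ and at $y\in\overline{B(x,\rho)}\setminus B_x$ are jointly uniformly nondegenerate. At large distances this follows by interpolating between (A1) and (A2). At bounded distances it follows from (A3) and the linear independence of $1,\vartheta_i,e^{iy\cdot\vartheta},\vartheta_ie^{iy\cdot\vartheta}$ on $S^{d-1}$ for $y\neq0$. Thus the proof of (4) applies under the conditioning. Condition 4 fails with conditional probability at most $\rho^d\tau L^{o(1)}=o(1)$. ∎

## 6. Domains inside the cells

Give each domain the weight
$$\theta(D)=\mathbf 1_{\overline D\subset G}\min(1,\operatorname{dist}(D,\Gamma_0)),$$
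and let $N_\Omega(u)$ be the sum of $\theta(D)$ over the nodal domains $D\subset\Omega$ of $u$.

**Proposition 11.** For large $L$ and all $R\ge L$,
$$\sum_\Omega\mathbb E\,N_\Omega(F)T\ge c\alpha R^d.$$

*Proof.* Fix a cell $\Omega$. All statements made w.o.p. concern a fixed-width neighbourhood of $\Omega$.

**Step 1: removing the switches.** Put $f^\circ=f-\sum_{x\in X}\varphi_x$. In case (a), make the mirror modification at each $-x$ as well, so that parity is preserved. Let $X^*=X\cup(-X)$ in case (a), and $X^*=X$ in case (b). Put $F^\circ=f^\circ+\alpha g$. By Lemma 9, w.o.p.
$$N_\Omega(F)=N_\Omega(F^\circ)-\sum_{x\in X^*\cap\Omega}b_x, \tag{5}$$
where $b_x$ indicates that the critical value of $F$ in $B_x$ is positive, and $b_{-x}=b_x$ in case (a).

Define $\tilde b_x$ in the same way from $f+\alpha\pi_{z,L}g$, where $z$ is a site nearest to $x$. Set $\tilde b_x=0$ if Lemma 9 does not apply. Then $\tilde b_x$ costs $L^{o(1)}$, and $\tilde b_x=b_x$ w.o.p.

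The critical value equals $f(x)+\alpha g(x)+O(\alpha^2\log^2L)$ w.o.p. So, given $f$, the indicator $\tilde b_x$ differs from $\mathbf 1_{g(x)>-f(x)/\alpha}$ with probability at most $\alpha L^{o(1)}$. By (2), the difference has conditional covariance $o(1)$ with $T$.

For a standard normal $Z$ with density $\gamma$, we have $\mathbb E\,\mathbf 1_{Z>s}H_{11}(Z)=H_{10}(s)\gamma(s)$. This is at most $-c$ for $|s|\le1/10$. Also $\sum_{x'\in X}K(x,x')^{11}=1+o(1)$. Hence
$$\mathbb E[-\tilde b_xT\,|f]\ge c. \tag{6}$$

**Step 2: a cheaper field with the same domains.** Let $S$ consist of the sites $z$ such that $\operatorname{dist}(z,\Gamma)\le4$ or $\inf_{B(z,2)}|f^\circ|_1\le\tau$. By Lemma 9 and the definition of a switch,
$$\delta(S,X)\ge\rho/2. \tag{7}$$

Take independent standard normals $\zeta_{z,i}$. Call $\lambda_{z,i}(g)+\eta\zeta_{z,i}$ a *coarse query*, and put
$$\hat g_z=\sum_i(\lambda_{z,i}(g)+\eta\zeta_{z,i})p_{z,i}.$$
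W.o.p., $\|\hat g_z-g\|_{C^1(B(z,2))}\le\eta L^{o(1)}$. Call $z\in S$ *delicate* if
$$\operatorname{dist}(z,\Gamma)\le4\quad\text{or}\quad\inf_{B(z,2)}|f+\alpha\hat g_z|_1\le\alpha\sqrt\eta .$$
Call $z\in S$ *exposed* if a delicate site lies within distance $6$ of it. Both properties are decided by coarse queries.

Let $S_\Omega$ be the set of sites of $S$ within distance $2$ of $\Omega$. Apply (4) to $f$ and to $F$, and use $1/L\le\alpha\sqrt\eta$. This gives
$$\mathbb E|S_\Omega|\le\alpha L^{d+o(1)},\qquad \mathbb E\,\#\{\text{exposed }z\in S_\Omega\}\le\alpha\sqrt\eta\,L^{d+o(1)}. \tag{8}$$

Put $g_z=\pi_{z,L}g$ at delicate sites, $g_z=\hat g_z$ at the other sites of $S$, and $g_z=0$ off $S$. Define
$$\tilde F=f^\circ+\alpha\sum_{z\in S}\chi_zg_z .$$
W.o.p., $\tilde F$ is $o(1)$-close to $F^\circ$. Indeed, $\tilde F-F^\circ=\alpha\sum_z\chi_z(g_z-g)$, and on $B(z,2)$ we have these bounds, up to constants:

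| Site $z$ | Upper bound for $\alpha\lvert g_z-g\rvert_1$ | Lower bound for $\lvert F^\circ\rvert_1$ |
|---|---|---|
| not in $S$ | $\alpha\log L$ | $\tau$ |
| in $S$, not delicate | $\alpha\eta L^{o(1)}$ | $\alpha\sqrt\eta$ |
| delicate | $L^{-3\omega}$ | $L^{-\omega}$ |

Within distance $2$ of $\Gamma$, only delicate sites contribute. There the speed (3) is $O(L^{-2\omega})$. Together with Lemma 8(2), this shows that $N_\Omega(F^\circ)-N_\Omega(\tilde F)$ is negligible w.o.p.

**Step 3: summing over the domains of $\tilde F$.** The domains with $S(D)=\emptyset$ are exactly the domains of $f^\circ$ with that property. Their total weight, truncated at $L^{d+1}$, depends only on $f$. It is therefore uncorrelated with $T$.

We divide the remaining domains into three classes. In each class we share the weight $\theta(D)$ among roots in $S(D)$, and compute the total at each root by exploration. W.o.p., no exploration aborts.

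*Class I: $|S(D)|>k_0$.* Share $\theta(D)$ equally among the sites of $S(D)$. For $k=2k_0,4k_0,\dots$, let $Y_{z,k}$ be the total at $z$ from domains with $k/2<|S(D)|\le k$. It is at most $L^{o(1)}/k$ and costs $kL^{o(1)}$. Since $\beta\le1$, (2) gives
$$|\mathbb E[Y_{z,k}T|f]|\le L^{o(1)}(k^{-1/2}+\rho^{-d/2}).$$
There are $O(\log L)$ relevant values of $k$. By (8), this class contributes at most $(k_0^{-1/2}+\rho^{-d/2})\,\alpha L^{d+o(1)}$.

*Class II: $|S(D)|\le k_0$, and $S(D)$ contains an exposed site.* Share $\theta(D)$ equally among the exposed sites of $S(D)$. The total at $z$ is at most $L^{o(1)}\mathbf 1_{z\text{ exposed}}$ and costs $k_0L^{o(1)}$. By (2), Cauchy–Schwarz and (8), this class contributes at most
$$k_0L^{o(1)}\,\mathbb E\sum_{z\in S_\Omega}\mathbb P(z\text{ exposed}\,|f)^{1/2}\le k_0\eta^{1/4}\alpha L^{d+o(1)}=\eta^{1/8}\alpha L^{d+o(1)}.$$

*Class III: $1\le|S(D)|\le k_0$, and $S(D)$ contains no exposed site.* Share $\theta(D)$ equally among the sites of $S(D)$. During exploration, first test whether each site encountered is exposed, and discard the component if it is. If the root is exposed, output $0$. This algorithm makes at most $k=k_0L^{o(1)}$ queries, all of them coarse.

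The Gram matrix of any set of distinct coarse queries is at least $\eta^2I$. If the queries are made at sites $z_1,\dots,z_k$, then (A2) gives
$$v_x\lesssim\eta^{-2}\sum_{i\le k}\delta(x,z_i)^{1-d}.$$
By (7), Hölder's inequality and the separation of $X$,
$$\sum_{x\in X}v_x^5\lesssim\Big(\frac k{\eta^2\rho}\Big)^5\le\rho^{-2}.$$
The output is at most $L^{o(1)}$. By the first bound in (2), this class contributes at most $\rho^{-1}\alpha L^{d+o(1)}$.

Thus the three classes together contribute $o(\alpha L^d)$.

**Step 4: conclusion.** Let $Y_L$ be the sum of all the terms in Step 3, minus $\sum_{x\in X^*\cap\Omega}\tilde b_x$. It costs $L^{O(1)}$. By (5) and Step 2, $\|N_\Omega(F)-Y_L\|_2$ is negligible. For $t=2L,4L,\dots$, put $Y_t=\min(t^{d+1},N_\Omega(F^t))$. Lemma 7 and (6) now give
$$\mathbb E\,N_\Omega(F)T\ge c\,\mathbb E|X^*\cap\Omega|-o(\alpha L^d).$$
Sum over the cells and use Lemma 10. ∎

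## 7. Domains near the walls

Put $\theta'(D)=\mathbf 1_{\overline D\subset G}-\theta(D)$, and let
$$N'=\sum_D\theta'(D)=N(F)-\sum_\Omega N_\Omega(F).$$
Only domains within distance $1$ of $\Gamma_0$ contribute to $N'$.

**Proposition 12.** If $d\ge3$, then $|\mathbb EN'T|\lesssim R^dL^{-1/5}$. If $d=2$ and (A4) holds, then $|\mathbb EN'T|\lesssim R^2L^{-\sigma}$.

*Proof.* Put $a_z(D)=\sup_D\chi_z$ and $m(D)=\sum_za_z(D)\ge1$. Both the diameter of $D$ and the number of balls $B(z,2)$ that it meets are $O(m(D))$. Take a partition of unity $(\psi_\ell)$ on $[1,\infty)$, indexed by dyadic $\ell$, with $\psi_\ell$ uniformly Lipschitz and supported in $[\ell/2,2\ell]$. The weights below change negligibly under the matching of Section 4.

*The case $d\ge3$.* Write $N'=\sum_{z,\ell}Y_{z,\ell}$, where
$$Y_{z,\ell}=\sum_D\theta'(D)\frac{a_z(D)}{m(D)}\psi_\ell(m(D)).$$
Then $\|Y_{z,\ell}\|_2\lesssim\|\nu_z(F)\|_2/\ell\lesssim1/\ell$. For $t\ge\ell$, explore $F^t$, taking $S$ to be the set of all sites and $k=C\ell$. This approximates $Y_{z,\ell}$ at cost $\ell t^{o(1)}$, with $L^2$ error negligible in $t$.

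Since $\beta\le3/4$, Lemma 7 and (2) give $|\mathbb EY_{z,\ell}T|\lesssim\ell^{-1/5}$. Moreover, $Y_{z,\ell}=0$ unless $\operatorname{dist}(z,\Gamma_0)\lesssim\ell$. Hence
$$|\mathbb EN'T|\lesssim R^d\sum_\ell\min(1,\ell/L)\,\ell^{-1/5}\lesssim R^dL^{-1/5}.$$

*The case $d=2$.* Use $\psi_\ell(1+\operatorname{diam}D)$ in place of $\psi_\ell(m(D))$. For each $\ell\lesssim R$, divide the sites into $O((R/\ell)^2)$ blocks of diameter $O(\ell)$. Let $Y$ be the sum of $Y_{z,\ell}$ over one block. By the first part of (A4), $\|Y\|_2\lesssim\ell^{1-\sigma}$.

For $t\ge\ell$, evaluate $Y$ on $f+\alpha Pg$ and truncate at $t^3$, where $P$ is given by (A4) for a concentric ball of radius $Ct$. This costs $O(t)$ and has $L^2$ error negligible in $t$. So $|\mathbb EYT|\lesssim\ell^{2-\sigma}$, by Lemma 7 and (2). Only $O((R/\ell)^2\min(1,\ell/L))$ blocks contribute. Summing over $\ell$ gives the claim. ∎

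**Proof of Theorem 4.** Under the hypotheses of Proposition 12, choose $a$ smaller than the exponent appearing there. Then fix $L$ large, independently of $R$. Propositions 11 and 12 give $\mathbb EN(F)T\ge c\alpha R^d$. Since $\mathbb ET=0$, Cauchy–Schwarz and Lemma 10 yield
$$\operatorname{Var}N(f)\ge\frac{(\mathbb EN(F)T)^2}{\mathbb ET^2}\ge c\alpha R^d,$$
and $\alpha$ is a positive constant.

In general, take $L=R$, so that $N'=0$. The same computation gives $\operatorname{Var}N(f)\ge cR^{d-a}$ for large $R$, for every small $a>0$. ∎

## 8. Dimension two

Let $f=f_n$ on the two-sphere of radius $R=n+\frac12$. Expand $f$ in angular modes about a point $x$. At distance $r$ from $x$, the mode of order $m$ has amplitude
$$\sqrt{\tfrac{(n-|m|)!}{(n+|m|)!}}\;\big|P_n^{|m|}(\cos(r/R))\big|\le\frac{(r/2)^{|m|}}{|m|!},$$
because the derivatives of the Legendre polynomial are largest in absolute value at $1$. The Bessel modes of the planar wave satisfy the same bound.

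Let $P_{x,t}$ be the projection onto the modes with $|m|\le C_1t$, where $C_1$ is a large constant. The remainder $f-P_{x,t}f$ is an eigenfunction with variance $O(e^{-ct})$ on $B(x,4t)$. Interior elliptic estimates and Markov's inequality give
$$\|f-P_{x,t}f\|_{C^1(B(x,3t))}\le e^{-ct}\quad\text{w.o.p.} \tag{9}$$
This is the second part of (A4). The first part is Theorem 3, for which we need two lemmas.

**Lemma 13.** Let $\mu$ be a probability measure, and let $Y_x$ be a function of $P_x\xi$, where the $P_x$ are orthogonal projections. Then
$$\operatorname{Var}\int Y_x\,d\mu\le\Big\|\int P_x\,d\mu\Big\|\int\operatorname{Var}Y_x\,d\mu .$$

*Proof.* For $q\ge1$, the kernel $h_x$ of $Y_x$ in the $q$-th Wiener chaos is fixed by $P_x\otimes I^{\otimes(q-1)}$. For a unit tensor $h$, Cauchy–Schwarz gives
$$\Big|\Big\langle h,\int h_x\,d\mu\Big\rangle\Big|^2\le\int\|(P_x\otimes I)h\|^2d\mu\int\|h_x\|^2d\mu.$$
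The first factor is at most $\|\int P_x\,d\mu\|$. Sum over the chaoses. ∎

**Lemma 14.** Let $x_1,\dots,x_M$ be equally spaced on a circle of radius $\ell/2$, with $\ell\le R/10$. Let $w$ be the distance between consecutive points. If $M$ and $w$ exceed suitable absolute constants, then
$$\Big\|\frac1M\sum_iP_{x_i,w}\Big\|\le10^{-4}.$$

*Proof.* On the complexified eigenspace, let $J(e)$ be the angular momentum along $e\in\mathbb R^3$. It is linear in $e$, and
$$\|J(e)\|=n|e|,\qquad [J(e),J(e')]=iJ(e\times e'),\qquad \sum_{s=1}^3J(e_s)^2=n(n+1)$$
for every orthonormal basis $(e_s)$.

Put $J_i=J(x_i/R)$ and $A_i=\chi(J_i/(C_1w))$, where $\chi\in C_c^\infty(\mathbb R)$ takes values in $[0,1]$ and equals $1$ on $[-1,1]$. Then $P_{x_i,w}\le A_i\le I$ and $\|J_iA_i\|\lesssim w$. Since $\|[J_i,J_k]\|\le\ell$, writing $\chi$ as a Fourier integral gives $\|[J_i,A_k]\|\lesssim\ell/w\lesssim M$. Thus, for a unit vector $u$ and $v=A_iA_kA_lu$,
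$$\|J_iv\|+\|J_kv\|+\|J_lv\|\lesssim w+M.$$

Suppose $x_i,x_k,x_l$ are pairwise at least $b\ell$ apart. Then the matrix with rows $x_i/R,x_k/R,x_l/R$ has least singular value at least $c(b)\ell/R$. Diagonalizing the associated quadratic form gives $J_i^2+J_k^2+J_l^2\ge c(b)\ell^2$. Hence $\|A_iA_kA_l\|\le C(b)(1/M+1/w)$.

The other triples form a fraction $O(b+1/M)$ of all triples. Expanding the cube,
$$\Big\|\frac1M\sum_iA_i\Big\|^3\le Cb+C(b)(1/M+1/w).$$
Choose $b$ small, and then $M$ and $w$ large. ∎

**Proof of Theorem 3.** We first treat the sphere. For an open disc $\Delta$, let $\mathrm{cr}_\Delta(x,y)$ be the least number of zeros of $f$ along a path from $x$ to $y$ in $\Delta$. Almost surely the nodal set is smooth, and each of its components in $\Delta$ separates $\Delta$. So the adjacency graph of the components of $\Delta\cap\{f\neq0\}$ is a tree, and $\mathrm{cr}_\Delta$ is its graph distance. In particular, it satisfies the four-point inequality
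$$\mathrm{cr}(A,C)+\mathrm{cr}(B,D)\le\max\{\mathrm{cr}(A,B)+\mathrm{cr}(C,D),\ \mathrm{cr}(A,D)+\mathrm{cr}(B,C)\}. \tag{10}$$

For points $x,y$ at distance $\ell\in[20,R/10]$, let $\Theta(x,y)=\mathrm{cr}_\Delta(x,y)$, where $\Delta$ has radius $\ell$ and is centred at their midpoint. Its law depends only on $\ell$. Write $\mu_\ell$ for its mean and $s_\ell$ for its $L^2$ norm. Summing $\nu_z$ along the segment gives $\|\Theta\|_4\lesssim\ell$.

Fix a large $M$ divisible by $4$, and take points as in Lemma 14. Then $2\ell/M\le w\le\pi\ell/M$. Let $\Delta$ be the concentric disc of radius $\ell$. Let $\Xi_i$ be the crossing distance from $x_i$ to $x_{i+1}$ for the field $P_{x_i,w}f$ in $B(x_i,2w)$, truncated at $w^2$. By (3), (4) and (9), w.o.p. in $w$,
$$\mathrm{cr}_\Delta(x_i,x_{i+1})\le\Xi_i\le\Theta(x_i,x_{i+1}).$$
Here we use that the flow moves points by an exponentially small amount, while w.o.p. the endpoints are much farther than that from the nodal set.

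Apply (10) to four equally spaced points among the $x_i$. The two terms on the left each have the law of $\Theta$ at distance $\ell$. Each sum on the right is bounded by a sum of $M/2$ of the $\Xi_i$, up to an $L^2$ error $O(M)$. By Lemmas 13 and 14, such a sum has standard deviation at most $0.01Ms_w+O(M)$. Its mean is at most $\frac12M\mu_w+O(M)$. Therefore
$$\mu_\ell\le\tfrac14M\mu_w+0.01Ms_w+CM,\qquad s_\ell\le\tfrac12M\mu_w+0.02Ms_w+CM.$$
Put $q_\ell=\mu_\ell+s_\ell/20$. Then $q_\ell\le0.275Mq_w+CM$. Since $M\le\pi\ell/w$ and $0.275\pi<0.9$,
$$\frac{q_\ell}\ell\le0.9\,\frac{q_w}w+\frac Cw .$$
Iterating down to a bounded scale gives $s_\ell\lesssim\ell^{1-\sigma}$ for some $\sigma\in(0,1)$.

A domain of diameter at least $t$ that meets $B(o,t/10)$ crosses the annulus with radii $t/10$ and $2t/5$. For large $t$, join $100$ equally spaced points on the circle of radius $t/4$ by paths realizing $\Theta$. The resulting loop winds around the annulus, so it meets every such domain. The number of these domains is thus at most one plus the sum of the $100$ values of $\Theta$. Cover a ball of radius $t$ by boundedly many balls of radius $t/10$. For bounded $t$, use the moments of $\nu_z$.

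Finally, $f_n$ converges locally in law, in $C^1$, to the planar wave. Skorokhod's representation, the flow (3) and Fatou's lemma transfer the bound on $s_\ell$ to the plane, with slightly larger discs. The same loop argument then applies. ∎

## 9. Proofs of Theorems 1 and 2

**Spheres and Berry's wave.** Rescale $S^d$ to radius $n+(d-1)/2$. Condition (A1) follows from elliptic estimates. The covariance is a normalized Gegenbauer polynomial. Its classical bound $C(n\sin\theta)^{-(d-1)/2}$ at angle $\theta$ gives (A2), and the Mehler–Heine limit gives (A3) [Sz, Theorems 7.32.2 and 8.1.1]. For Berry's wave, (A1)–(A3) are immediate from the properties of $j$. Section 8 gives (A4) when $d=2$. Theorem 4 now yields the lower bound in Theorem 1, and Theorem 2(1).

**The upper bound on $S^2$.** For dyadic $\ell\lesssim n$, put $a_x(D)=(1-\operatorname{dist}(x,D)/\ell)_+$ and
$$Y_{x,\ell}=\sum_D\psi_\ell(1+\operatorname{diam}D)\frac{a_x(D)}{\int a_y(D)\,dy}.$$
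Then $N=\sum_\ell\int Y_{x,\ell}\,dx$. The denominator is $\gtrsim\ell^2$, so Theorem 3 gives $\|Y_{x,\ell}\|_2\lesssim1/\ell$.

As in Section 7, for $t\ge\ell$ the variable $Y_{x,\ell}$ is approximated by a function of $P_{x,Ct}\xi$, with $L^2$ error negligible in $t$. By Schur's lemma, the average of $P_{x,Ct}$ over the sphere is a scalar, and by taking traces this scalar is $O(t/n)$. Apply Lemma 13 to the first approximation and to the successive dyadic differences. This gives
$$(\operatorname{Var}N)^{1/2}\lesssim n^2\sum_\ell(\ell/n)^{1/2}\ell^{-1}\lesssim n^{3/2}.$$

**The harmonic oscillator.** We carry out the computation of [HZZ] slightly off the diagonal. The covariance of $\Phi_h$ is
$$\Pi(x,y)=\frac1{2\pi}\int_{-\pi}^{\pi}U_h(t-i0,x,y)e^{itE/h}\,dt,$$
where $U_h$ is Mehler's kernel. Let $x,y$ be close to $x_0$. Using smooth cutoffs, split the circle of times into small neighbourhoods of $0$ and $\pi$, and the rest.

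On the rest, the amplitude is $O(h^{-d/2})$. At $x=y=x_0$ the phase is $tE-|x_0|^2\tan(t/2)$, whose second derivative does not vanish there. This part is $O(h^{-(d-1)/2})$ by van der Corput's lemma.

Near $t=0$, use the Fourier form of Mehler's formula. It has amplitude $(2\pi h)^{-d}(\cos t)^{-d/2}$ and phase
$$tE-\tfrac12(|x|^2+|p|^2)\tan t+\frac{x\cdot p}{\cos t}-y\cdot p .$$
Integration by parts in $t$ localizes $|p|$ near $\kappa(x)=\sqrt{2E-|x|^2}$. The part near $t=\pi$ has the same form with $y$ replaced by $-y$. Its phase has no critical point in $p$, because $x_0\ne0$, so it is $O(h^\infty)$.

For the part near $t=0$, write $p=s\vartheta$ with $\vartheta\in S^{d-1}$. When $x=y$, the phase has the unique critical point $(t,s)=(0,\kappa(x))$, with Hessian determinant $-\kappa(x)^2$. Stationary phase in $(t,s)$ gives
$$\Pi(x,y)=h^{1-d}\int_{S^{d-1}}e^{i\Psi(x,y,\vartheta)/h}A(x,y,\vartheta;h)\,d\vartheta+O(h^{-(d-1)/2}).$$
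Here $\Psi=\kappa(x)(x-y)\cdot\vartheta+O(|x-y|^2)$, smoothly in $\vartheta$. The amplitude $A$ has bounded derivatives, and $A(x,x,\vartheta;h)=c\,\kappa(x)^{d-2}+O(h)$ with $c>0$. The error bound persists after applying $h\partial_x$ and $h\partial_y$.

Normalize $\Phi_h$ to unit variance, translate $x_0$ to the origin, dilate by $1/h$, and put $R=r/h$. The last formula gives (A1) and (A3). For small $r$, stationary phase in $\vartheta$ gives (A2). Theorem 4 then proves Theorem 2(2). ∎

## References

[AB] M. Aizenman, A. Burchard, *Hölder regularity and dimension bounds for random curves*, Duke Math. J. 99 (1999).

[AKN] M. Aizenman, H. Kesten, C. M. Newman, *Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation*, Comm. Math. Phys. 111 (1987).

[AW] J.-M. Azaïs, M. Wschebor, *Level Sets and Extrema of Random Processes and Fields*, Wiley, 2009.

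[BMM1] D. Beliaev, M. McAuley, S. Muirhead, *Fluctuations of the number of excursion sets of planar Gaussian fields*, Probab. Math. Phys. 3 (2022).

[BMM2] D. Beliaev, M. McAuley, S. Muirhead, *A covariance formula for the number of excursion set components of Gaussian fields and applications*, arXiv:2303.07823.

[BMM3] D. Beliaev, M. McAuley, S. Muirhead, *A central limit theorem for the number of excursion set components of Gaussian fields*, Ann. Probab. 52 (2024).

[BS] E. Bogomolny, C. Schmit, *Percolation model for nodal domains of chaotic wave functions*, Phys. Rev. Lett. 88 (2002).

[HZZ] B. Hanin, S. Zelditch, P. Zhou, *Nodal sets of random eigenfunctions for the isotropic harmonic oscillator*, arXiv:1310.4532.

[NS1] F. Nazarov, M. Sodin, *On the number of nodal domains of random spherical harmonics*, Amer. J. Math. 131 (2009).

[NS2] F. Nazarov, M. Sodin, *Fluctuations in the number of nodal domains*, J. Math. Phys. 61 (2020), arXiv:2006.07730.

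[SS] O. Schramm, J. Steif, *Quantitative noise sensitivity and exceptional times for percolation*, Ann. of Math. 171 (2010).

[Sz] G. Szegő, *Orthogonal Polynomials*, 4th ed., AMS, 1975.

[W] H. E. Warren, *Lower bounds for approximation by nonlinear manifolds*, Trans. Amer. Math. Soc. 133 (1968).
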